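\documentclass{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}\def\E{\mathbb E}\def\bE{\mathbf E}\def\eps{\varepsilon}
\def\cH{\mathcal H}\def\cC{\mathcal C}\def\cK{\mathcal K}\def\cV{\mathcal V}\def\cZ{\mathcal Z}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The stochastic viscous Benjamin-Ono equation]{Convergence of the stochastic viscous Benjamin-Ono equation to the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the viscous Benjamin-Ono equation on the line, driven by conservative white noise and started in equilibrium, converges under 1:2:3 scaling to the KPZ fixed point. The ratio of dispersion to viscosity is arbitrary and fixed. The dispersion destroys both the Cole-Hopf linearization and the comparison principle. The main new ingredient is an analytic continuation in the dispersion coefficient, together with a proof that every non-constant Taylor coefficient vanishes in the scaling limit.
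\end{abstract}

\maketitle

\section{Introduction}

This paper determines the large-scale behaviour of the stochastic viscous Benjamin-Ono equation
\begin{equation}\label{sbo}
u_t+\theta Hu_{xx}=uu_x+\tfrac12u_{xx}+\xi_x,\qquad x\in\R .
\end{equation}
Here $H$ is the Hilbert transform, $\xi$ is space-time white noise, $\theta\in\R$, and the initial datum is spatial white noise. Any positive viscosity $\nu$, with any non-zero noise strength and non-linearity, reduces to \eqref{sbo} by rescaling. Then $\theta$ is the dispersion coefficient divided by $2\nu$.

Without viscosity and noise, \eqref{sbo} is the Benjamin-Ono equation. Tao \cite{tao} proved that it is globally well-posed in $H^1$. He observed that $H$ acts as $-i$ on positive frequencies, so that a complex Cole-Hopf transformation removes the worst part of the non-linearity. He also pointed to the viscous equation as a subject for further study. Well-posedness is now known in $H^s$ for all $s>-1/2$ \cite{gkt,klv}, and soliton resolution is known for localized data \cite{ggm}. White noise does not decay and lies just below $H^{-1/2}_{loc}$, and for such data the long-time question is a statistical one.

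When $\theta=0$, \eqref{sbo} is the derivative of the KPZ equation, which the real Cole-Hopf transformation linearizes. Its height fluctuations have order $t^{1/3}$ \cite{bqs} and converge to the KPZ fixed point \cite{qs,virag,wu}. The KPZ universality conjecture predicts the same limit for every $\theta$. This prediction has a physical setting: quantum Hall edges have Benjamin-Ono dispersion \cite{wieg}, and are expected to show KPZ scaling once dissipation and noise are included \cite{dg}. However, for $\theta\ne0$ the Cole-Hopf transformation leaves a non-linear term of top order. There is also no comparison principle, because the kernel of $H\partial_x^2$ is odd.

Stationary solutions of \eqref{sbo} are defined by a martingale problem (Definition \ref{def-sol}). The \emph{height} $\mathsf h(t,\cdot)$ is the primitive of $u(t)$, normalized so that $\mathsf h(0,0)=0$ and $\mathsf h(t,\cdot)-\mathsf h(0,\cdot)$ has spatial mean zero (see Section \ref{sec-end}). Let $\mathfrak L$ be the directed landscape \cite{dov}, and let $B$ be an independent two-sided Brownian motion of variance $2$. The KPZ fixed point \cite{mqr} started from $B$ is
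$$\mathfrak h(t,x):=\sup_y\big(B(y)+\mathfrak L(0,y;t,x)\big),\qquad \mathfrak h(0,x):=B(x).$$

\begin{theorem}\label{main}
Let $\theta\in\R$. Then \eqref{sbo} has a stationary solution, unique in law. As $\eps\to0$,
$$\eps^{1/2}\,\mathsf h(2\eps^{-3/2}t,\,2\eps^{-1}x)\to\mathfrak h(t,x)$$
in the sense of finite-dimensional distributions, jointly in $t\ge0$ and $x\in\R$.
\end{theorem}

\begin{corollary}\label{cor}
The law of $(t/2)^{-1/3}\mathsf h(t,0)$ converges to the Baik-Rains distribution as $t\to\infty$, and $\operatorname{Var}\mathsf h(t,0)$ is comparable to $t^{2/3}$ for large $t$.
\end{corollary}

No coefficient is sent to zero with $\eps$, in contrast with weak universality results such as \cite{hq}. To our knowledge even the exponent $1/3$ is new for $\theta\neq0$.

The closest earlier work concerns exclusion processes. Quastel and Valk\'o \cite{qv}, building on Sethuraman \cite{seth}, transferred the superdiffusive exponent, in the sense of Laplace transforms, from TASEP to finite-range models by comparing resolvents. We use this comparison in Lemma \ref{height}. Quastel and Sarkar \cite{qs} introduced the idea of approaching the fixed point by estimating a difference of generators through the Dirichlet form, using information on the location of maximizers. That idea is also our starting point. Our solution theory follows Gubinelli and Perkowski \cite{gp1,gp2}.

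We now describe the method. Benjamin-Ono dispersion has the same order as the viscosity. As a result the resolvent of \eqref{sbo} is holomorphic and bounded in the strip $|\operatorname{Im}\theta|<1/2$, uniformly in $\eps$. It therefore suffices to show that its non-constant Taylor coefficients at $\theta=0$ tend to zero. These involve only the KPZ equation, for which Cole-Hopf is available. The energy estimate shows only that they are bounded, and the smallness comes from three observations.
\begin{itemize}
\item The gradient of a large-scale observable lives near the peaks of the height, where polymers end.
\item Polymers of the time-reversed equation avoid these points, by a correlation inequality.
\item A source placed where reversed polymers do not end is absorbed in a time independent of $\eps$. In such a time it stays near the peaks, so the argument can be iterated.
\end{itemize}

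\section{Notation}

We write $X\lesssim Y$ for $X\le CY$ with $C$ independent of $\eps\in(0,1]$. Let $\mu$ be the law of white noise $u$ on $\R$. We identify $u$ with its primitive $h$ modulo constants, which is a standard two-sided Brownian motion. We use $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ both in $L^2:=L^2(\mu)$ and in $\cK:=L^2(\mu\times dx)$. Convolutions and $H$ act on $\cK$ in the $x$ variable.

Let $\cC$ be the space of polynomials in the variables $u(\phi)$, $\phi\in C_c^\infty$. The gradient $DF(h,x)$ is defined by
$$\partial_sF(h+s\psi)|_{s=0}=\int DF(h,x)\psi(x)\,dx,\qquad\psi\in C_c^\infty,$$
so that $Du(\phi)=-\phi'$. For $\lambda>0$ put
$$\|F\|_\lambda^2:=\lambda\|F\|^2+\tfrac12\|DF\|^2 .$$
Let $\cH^1$ be the completion of $\cC$ in any of these equivalent norms. By the chaos expansion, it consists of those $F\in L^2$ whose weak gradient lies in $\cK$. Its dual is $\cH^{-1}$, and $D^*:\cK\to\cH^{-1}$ is the adjoint of $D$.

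\section{The resolvent, and well-posedness}

On $\cC$ the generator of \eqref{sbo} is
$$L_\theta:=-\tfrac12D^*D-\theta D^*HD+N,\qquad NF:=\tfrac12\int{:}u(x)^2{:}\,DF(x)\,dx .$$
Let $a_x$ be the annihilation operator of $u$, so that $DF(x)=-\partial_xa_xF$. Expanding the Wick product and integrating by parts gives $N=N_+-N_+^*$, where $N_+$ raises the chaos degree by one and
$$\langle G,N_+F\rangle=\tfrac12\int\langle a_x^2G,DF(x)\rangle\,dx .$$
If $G$ has degree $n+1$, the Sobolev inequality applied to $y\mapsto a_xa_yG$ gives $\int\|a_x^2G\|^2dx\le n(n+1)\|G\|^2+n\|DG\|^2$. Hence
\begin{equation}\label{graded}
|\langle G,N_+F\rangle|\lesssim (n+1)\|G\|_{\cH^1}\|F\|_{\cH^1}.
\end{equation}
In particular $N$ maps $\cC$ into $\cH^{-1}$. It is skew-symmetric and so closable. Let $\cV\subset\cH^1$ be the completion of $\cC$ in the norm $\|F\|_{\cH^1}+\|NF\|_{\cH^{-1}}$.

\begin{definition}\label{def-sol}
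A \emph{stationary solution} of \eqref{sbo} is a stationary, stochastically continuous process $u(t)$ with marginal $\mu$ and the following two properties.

(i) $\E|\int_0^tG(u(s))\,ds|^2\le C(1+t^2)\|G\|_{\cH^{-1}}^2$ for $G\in L^2$. The integral therefore extends to $G\in\cH^{-1}$.

(ii) $F(u(t))-\int_0^tL_\theta F(u(s))\,ds$ is a martingale for each $F\in\cC$.
\end{definition}

For $\theta=0$ the Cole-Hopf solution has these properties \cite{gp1,gp2}.

\begin{proposition}\label{wp}
Let $\lambda>0$ and $|\operatorname{Im}\theta|<1/2$. Then $\lambda-L_\theta:\cV\to\cH^{-1}$ is invertible. Its inverse $R^\theta_\lambda$ is holomorphic in $\theta$, and $\lambda R_\lambda^\theta$ is a contraction on $L^2$. For real $\theta$ there is a stationary solution, unique in law. It is Markov, and its semigroup $P^\theta_t$ has resolvent $R^\theta_\lambda$.
\end{proposition}

\begin{proof}
Since $H$ is skew and has norm one,
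\begin{equation}\label{coercive}
\operatorname{Re}\langle(\lambda-L_\theta)F,F\rangle\ge\lambda\|F\|^2+(\tfrac12-|\operatorname{Im}\theta|)\|DF\|^2,\qquad F\in\cV.
\end{equation}
So $\lambda-L_\theta$ is bounded below, locally uniformly in $\theta$. By the method of continuity it suffices to show that the range is dense when $\theta=0$.

We use the graded argument of \cite{svy}. Suppose that $F=\sum F_n\in\cH^1$ annihilates the range. Testing against $F_{\le n}$ and using \eqref{graded} gives
$$\|F_{\le n}\|_\lambda^2\lesssim(n+1)\|F_n\|_{\cH^1}\|F_{n+1}\|_{\cH^1}.$$
The right side has lower limit zero, because $\sum\|F_n\|_{\cH^1}^2<\infty$. Thus $F=0$. This proves the claims about $R^\theta_\lambda$, and the Lumer-Phillips theorem gives a contraction semigroup $P_t^\theta$.

Now let $\theta$ be real. By (i), property (ii) extends to $F\in\cV$. Taking $F=R^\theta_\lambda G$ with $G\in L^2$ gives
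$$\E\Big[\int_0^\infty e^{-\lambda s}G(u(t+s))\,ds\,\Big|\,u(r),\,r\le t\Big]=R^\theta_\lambda G(u(t)).$$
Inverting the Laplace transform shows that every stationary solution is Markov with semigroup $P^\theta_t$. In particular $P^0_t$ is the Cole-Hopf semigroup.

For existence, let $V_s$ be composition with the linear flow $e^{-s\theta H\partial_x^2}$. This flow preserves $\mu$, and $V_s$ is unitary on $\cH^1$. Put $Q:=-\theta D^*HD$ and $Q_n:=n(V_{1/n}-1)$. Then $Q_nF\to QF$ in $\cH^{-1}$ for $F\in\cH^1$. The operator $L_0+Q_n$ generates the Cole-Hopf process interrupted by jumps at rate $n$, so its resolvent $R^{(n)}_\lambda$ preserves positivity. Since $Q_n$ is dissipative, \eqref{coercive} gives
$$\|R^\theta_\lambda G-R^{(n)}_\lambda G\|_{\cH^1}\le C_\lambda\|(Q-Q_n)R^\theta_\lambda G\|_{\cH^{-1}}\to0 .$$
Thus $P^\theta_t$ is a Markov semigroup preserving $\mu$. Its stationary process satisfies (i), by Dynkin's formula for $R^\theta_1G$. It satisfies (ii), by approximating $(1-L_\theta)F$ in $\cH^{-1}$ by elements of $L^2$.
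\end{proof}

For real $\theta$ there is equality in \eqref{coercive}. Hence
\begin{equation}\label{energy}
\|R_\lambda^\theta G\|_\lambda^2=\langle G,R^\theta_\lambda G\rangle,\qquad\|R^\theta_\lambda D^*c\|_\lambda^2\le2\|c\|^2,
\end{equation}
\begin{equation}\label{dissip}
\int_0^t\|DP^\theta_sF\|^2ds=\|F\|^2-\|P_t^\theta F\|^2 .
\end{equation}
We abbreviate $P_t:=P_t^0$ and $R_\lambda:=R^0_\lambda$. The map $h\mapsto-h$ conjugates $N$ to $-N$, and hence conjugates $R_\lambda$ to $R_\lambda^*$.

\section{The Cole-Hopf transformation, and an absorption estimate}

Let $\cZ_t(x,y)$ be the fundamental solution of $Z_t=\frac12Z_{yy}+Z\xi$ from $(0,x)$ to $(t,y)$. Let $p_t$ be the heat kernel, and put $\bar\cZ_t(x,y):=\cZ_t(x,y)/p_t(y-x)$. The KPZ evolution of $h$ and the polymer endpoint density are
$$h_t(y):=\log\int e^{h(x)}\cZ_t(x,y)\,dx,\qquad M_t(x|y):=e^{h(x)-h_t(y)}\cZ_t(x,y).$$
Note that $M_t(x|y)$ is the gradient of $h_t(y)$. We write $\bE$ for expectation over the noise with $h$ fixed, and $\E$ for the full expectation. We use three published results.

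\smallskip
(K1) \cite{ajrs,mf}. The field $\bar\cZ$ is continuous and positive. For fixed $t$, the law of $\bar\cZ_t(\cdot+a,\cdot+b)$ does not depend on $a,b$. For all $p\in\R$ and $T>0$, $\sup_{t\le T}\bE\bar\cZ_t(0,0)^p<\infty$. The fundamental solutions satisfy the Chapman-Kolmogorov equation and are independent over disjoint time intervals.

\smallskip
(K2) \cite{bqs}. Let $h\sim\mu$ with $h(0)=0$, and let $S(t,dx)$ be the space-time correlation measure of $\partial_xh_t$. Then $\operatorname{Var}h_t(0)\lesssim(1+t)^{2/3}$ and $\int x^2S(t,dx)\lesssim(1+t)^{4/3}$.

\smallskip
(K3) \cite{wu}. The field $\eps^{1/2}\big(\log\cZ_{2\eps^{-3/2}t}(2x/\eps,2y/\eps)+\eps^{-3/2}t/12\big)$ converges in law, locally uniformly, to $\mathfrak L(0,x;t,y)$. If the rescaled initial height is a fixed continuous $f\le C(1+|x|)$, then the rescaled height converges in law to $\sup_x(f(x)+\mathfrak L(0,x;t,y))$.

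\smallskip
Gaussian integration by parts shows that $S(t,dx)=\E M_t(x|0)\,dx$. For bounded $t$, (K2) follows from (K1). By stationarity $\E h_t(0)$ is linear in $t$, so (K2) and (K3) give $\E h_t(0)=-t/24$.

For $c\in\cK$ define
$$\mathsf M_tc(h,x):=\bE\int M_t(x|y)c(h_t,y)\,dy,\qquad m_t:=\mathsf M_t1,\qquad\bar m_T:=\int_0^\infty m_t\,e^{-t/T}\frac{dt}T .$$
Thus $m_t(h,x)$ is the density of polymers of length $t$ which end at $x$. The chain rule gives $DP_tF=\mathsf M_tDF$ for $F\in\cC$. Since $\int M_t(x|y)\,dx=1$ and $\mu$ is invariant, $\mathsf M_t$ preserves integrals with respect to $\mu\times dx$. By Cauchy-Schwarz,
\begin{equation}\label{weighted}
\|m_T^{-1/2}\,\mathsf M_Tc\|\le\|c\|,\qquad\|\bar m_T^{-1/2}\,T^{-1}DR_{1/T}F\|\le\|DF\| .
\end{equation}
The second bound extends to $F\in\cH^1$ by density and Fatou's lemma.

\begin{lemma}[Absorption]\label{absorb}
Let $c\in\cK$, $\eta>0$ and $0<\lambda\le1/T$. Put $E_{T,\eta}:=\{(h,x):\bar m_T(-h,x)>\eta\}$. Then
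$$\|(R_\lambda-R_{1/T})D^*c\|_\lambda\le3\eta^{1/2}\|c\|+3\|c1_{E_{T,\eta}}\| .$$
\end{lemma}

\begin{proof}
The contribution of $c1_{E_{T,\eta}}$ is handled by \eqref{energy}, so we may assume that $c$ vanishes on $E_{T,\eta}$. Let $Y:=(R_\lambda-R_{1/T})D^*c=(T^{-1}-\lambda)R_\lambda R_{1/T}D^*c$. By \eqref{energy}, and by \eqref{weighted} conjugated by $h\mapsto-h$,
$$\|Y\|_\lambda^2=(T^{-1}-\lambda)\langle c,DR_{1/T}^*Y\rangle\le\eta^{1/2}\|c\|\,\|DY\| .\qedhere$$
\end{proof}

Although $m_t$ has mean one, it is small at most points.

\begin{lemma}\label{singular}
Both $m_T(\cdot,0)$ and $\bar m_T(\cdot,0)$ tend to zero in $\mu$-probability as $T\to\infty$.
\end{lemma}

\begin{proof}
Call either function $m$. Let $\tau=1$ in the first case, and let $\tau$ be an independent exponential variable of mean one in the second. Sample $X$ from $M_{T\tau}(\cdot|0)$. By translation invariance, $h(X+\cdot)-h(X)$ has law $m\mu$.

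Write $T=2\eps^{-3/2}$, condition on $\tau$, and rescale as in (K3). Then $h$ becomes $B$, and $\log\cZ_{T\tau}(\cdot,0)$ converges to an independent parabolic Airy process $\mathcal A$. On compact intervals, the increments of $\mathcal A$ are absolutely continuous with respect to those of an independent copy $B'$ of $B$ \cite{ch}. In particular $B+\mathcal A$ has a unique maximizer $X_*$. The rescaled $X$ is tight by (K2), and it is sampled at inverse temperature $\eps^{-1/2}$. It therefore converges to $X_*$, jointly with the two processes. So the rescaled law $m\mu$ converges weakly to the law $\pi$ of $B(X_*+\cdot)-B(X_*)$.

We claim that $\pi$ is singular to the law of $B$. Let $X_*'$ be an interior maximizer of $B+B'$ on a compact interval, and put $B'':=(B-B')/2$. For small $r>0$,
$$B(X'_*+r)-B(X'_*)\le B''(X'_*+r)-B''(X'_*).$$
Now $B''$ has variance one and is independent of $X_*'$. Hence $\pi$-almost every path $g$ satisfies $\limsup_{r\downarrow0}g(r)/\sqrt{2r\log\log(1/r)}\le1$. For $B$ this upper limit is $\sqrt2$, which proves the claim.

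Given $\delta>0$, choose an open set $O$ of paths with $\pi(O)=1$ and $\mathbb P(B\in O)<\delta$. In rescaled variables, $\mu(m>\eta)\le\delta+\eta^{-1}(m\mu)(O^c)$. The last term tends to zero.
\end{proof}

Finally, put $\bar\rho_t(h,x|y):=\bE M_t(x|y)$ and $b(t):=\|\bar\rho_t(\cdot|y)\|^2$. The latter does not depend on $y$. We claim that
\begin{equation}\label{overlap}
\int_0^tb(s)\,ds\lesssim(1+t)^{2/3}.
\end{equation}
To see this, apply \eqref{dissip} to $F=h(\ell)-h(0)$, for which $DP_sF=\bar\rho_s(\cdot|\ell)-\bar\rho_s(\cdot|0)$. The right side of \eqref{dissip} is at most $\E|F(h_t)-F(h)|^2\le4\operatorname{Var}h_t(0)$. As $\ell\to\infty$, $\bar\rho_s(\cdot|\ell)$ tends to zero locally in $L^1$. The claim follows from Fatou's lemma and (K2).

\section{A majorant for gradients}

An \emph{observable} is a family of functions, indexed by $\eps$, of the form
\begin{equation}\label{obs}
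F(h)=\bE\,\varphi\big(\eps^{1/2}h_{\tau_1}(y_1),\dots,\eps^{1/2}h_{\tau_d}(y_d)\big).
\end{equation}
Here $\eps^{3/2}\tau_j\ge0$ and $\eps y_j$ do not depend on $\eps$. The function $\varphi$ is bounded together with all its derivatives, and is unchanged when the same constant is added to all its arguments.

Fix an observable $F$ and a number $\alpha>0$. Put $\lambda:=\alpha\eps^{3/2}$ and $\Phi:=\lambda R_\lambda F$. Thus $\Phi$ is obtained from \eqref{obs} by replacing each $\tau_j$ by $t+\tau_j$ and integrating against $\lambda e^{-\lambda t}dt$. Define $\varrho\ge0$ by
$$\varrho(h,x)^2:=\eps\sum_j\int_0^\infty\lambda e^{-\lambda t}\,\bar\rho_{t+\tau_j}(h,x|y_j)^2\,dt .$$
From \eqref{overlap} we have
\begin{equation}\label{size}
\|\varrho\|^2\lesssim\eps\lambda^{1/3}\lesssim\lambda .
\end{equation}
This matches the size of $\|D\Phi\|^2$ allowed by \eqref{energy}. It is here that the sharp exponent in (K2) is needed.

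For a family $c\in\cK$ indexed by $\eps$, we write
$$[c]:=\limsup_{\eps\to0}\lambda^{-1/2}\|c\| .$$

\begin{definition}
A family $c$ is \emph{dominated} if for every $\delta>0$ there is a non-negative $\kappa\in C_c(\R)$, independent of $\eps$, with $[(|c|-\kappa*\varrho)_+]\le\delta$.
\end{definition}

By \eqref{size} one may equally allow $\kappa\in L^1$. Convolution with a fixed $L^1$ function preserves domination.

Replacing $h$ by $h+\psi$ changes $M_t$ and $\bar\rho_t$ by a factor of at most $e^{2\|\psi\|_\infty}$. Accordingly, we call a probability law $w\mu$ \emph{tilted} if $w(h+\psi)\le e^{6\|\psi\|_\infty}w(h)$ for all bounded continuous $\psi$. Under a tilted law, the Cameron-Martin shift $u\mapsto u+p1_{[a,b]}$ gives
\begin{equation}\label{tilt}
\E\,e^{p(h(b)-h(a))}\le e^{(p^2/2+6|p|)(b-a)},\qquad p\in\R,\ a<b.
\end{equation}
Taking $p=\pm(b-a)^{-1/2}$ shows that $h(b)-h(a)$ is $O((b-a)^{1/2})$ in every $L^q$, $q<\infty$, when $b-a\le1$. The law proportional to $\varrho(h,y)^2\mu$ is tilted for almost every $y$.

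We first show that dominated sources are absorbed.

\begin{proposition}\label{peaks}
If $c$ is dominated and $\eta>0$, then $[c1_{E_{T,\eta}}]\to0$ as $T\to\infty$.
\end{proposition}

\begin{proof}
We may take $c=\kappa*\varrho$. Let $\nu_y$ be the law proportional to $\varrho(h,y)^2\mu$. By Cauchy-Schwarz and \eqref{size}, it suffices to show that $\nu_y(\bar m_T(-h,x)>\eta)\to0$, uniformly in $\eps$, in $y$, and in bounded $x-y$.

Normalize $h(y)=0$. Then $\varrho(h,y)$ is a decreasing function of the path $h$, and $q(h):=e^{h(x)}\bar m_T(-h,x)$ is increasing. Indeed, in both cases $h$ appears only in the denominator of $M_t$. Brownian motion pinned at $y$ has non-negative covariances, so it is positively associated \cite{pitt}. (To pass from finite to infinite dimensions, condition on finer and finer grids; this preserves monotonicity.) Hence $\nu_y(q>a)\le\mu(q>a)$ for every $a$.

For any $\Lambda>0$ we conclude that
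$$\nu_y(\bar m_T(-h,x)>\eta)\le\nu_y(h(x)<-\Lambda)+\mu(h(x)>\Lambda)+\mu(\bar m_T(\cdot,0)>\eta e^{-2\Lambda}).$$
Let $T\to\infty$ using Lemma \ref{singular}, and then let $\Lambda\to\infty$ using \eqref{tilt}.
\end{proof}

The next estimate will let us discard the tail of the Hilbert kernel. Put $J_\ell:=(2\ell)^{-1}1_{[-\ell,\ell]}$.

\begin{proposition}\label{lowfreq}
If $c$ is dominated, then $[J_\ell*c]\to0$ as $\ell\to\infty$.
\end{proposition}

\begin{proof}
We may take $c=\varrho$. Fix $T$ and $\eta$. We have $\bar\rho_{t+T}=\mathsf M_T\bar\rho_t$, and the times $t+\tau_j\le T$ contribute $O_T(\eps\lambda)$ to $\|\varrho\|^2$. So \eqref{weighted} and \eqref{overlap} give
$$[\varrho1_{m_T<\eta}]^2\lesssim\eta,$$
with a constant independent of $T$.

For the remaining part, sample $(h,y)$ with density proportional to $\varrho^2$, and independently sample $r$ with density $J_\ell*J_\ell$. Let $\nu^{\eps,\ell}$ be the law of $h(y+r+\cdot)-h(y+r)$. By Cauchy-Schwarz,
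$$\|J_\ell*(\varrho1_{m_T\ge\eta})\|^2\le\|\varrho\|^2\,\nu^{\eps,\ell}(m_T(\cdot,0)\ge\eta).$$
By Lemma \ref{singular}, it therefore suffices to show that
\begin{equation}\label{far}
\limsup_{\ell\to\infty}\sup_\eps\nu^{\eps,\ell}(m_T(\cdot,0)\ge\eta)\le\mu(m_T(\cdot,0)\ge\eta).
\end{equation}

The laws $\nu^{\eps,\ell}$ are tight on $C(\R)$, by \eqref{tilt}. Let $\nu$ be any limit point as $\ell\to\infty$. The derivative of $\log\varrho(h,y)^2$ in a direction $\psi$ is $2\psi(y)-\int\psi\,d\sigma$, where $\sigma$ is a positive measure of mass two depending on $(h,y)$. Translate $\psi\in C_c^\infty$ by $y+r$. The absolute value of this derivative then has average at most $2\|\psi\|_{L^1}/\ell$ over $r$. Gaussian integration by parts therefore gives, under $\nu^{\eps,\ell}$,
$$\E\big[u(\psi')e^{isu(\psi')}\big]=is\|\psi'\|_{L^2}^2\,\E\,e^{isu(\psi')}+O(\|\psi\|_{L^1}/\ell).$$
Thus under $\nu$ the variable $u(\phi)$ is a centred Gaussian of variance $\|\phi\|_{L^2}^2$ whenever $\int\phi=0$. If $\phi_n$ are wider and wider bumps of integral one, then $u(\phi_n)$ is Cauchy in $L^2(\nu)$. Call its limit $\gamma$. Then $u-\gamma$ is white noise.

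We need two properties of $m_T(\cdot,0)$ on $C(\R)$, where we set $M_T=0$ if its denominator diverges.

First, it is unchanged when $\gamma x$ is added to $h$. Indeed, by (K1) and completion of the square in $p_T$, this addition replaces $M_T(x|y)$ in law by $M_T(x|y+\gamma T)$.

Second, it is upper semicontinuous. Restrict the integral in the denominator of $M_T$ to $[-n,n]$. The resulting function is finite, by (K1) and the exponential decay of $p_T(y)/\int_{-1}^1p_T(y-z)\,dz$. It is continuous in $h$, and it decreases to $m_T(\cdot,0)$ as $n\to\infty$.

So $\{m_T(\cdot,0)\ge\eta\}$ is closed and has the same probability under $\nu$ as under $\mu$. This proves \eqref{far}.
\end{proof}

\section{Propagation of the majorant}

For odd $k\in C_c^\infty$ put $A_kF:=D^*(k*DF)$. This is the generator of the linear flow $U^k_s:=\exp(sk''*)$, which preserves $\mu$. For $\chi\in C_c([0,\infty))$ put $I_\chi:=\int\chi(t)P_t\,dt$. A \emph{word} is an operator, independent of $\eps$, of the form
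$$W=I_{\chi_n}A_{k_n}\cdots I_{\chi_1}A_{k_1}I_{\chi_0}.$$

\begin{proposition}\label{words}
Let $W$ be a word. Then $W\Phi\in\cH^1$ and $c:=DW\Phi$ is dominated. Moreover $\lambda^{-1/2}\|c(\cdot+r)-c\|\to0$ as $r\to0$, uniformly in $\eps$.
\end{proposition}

\begin{proof}
Let the $\chi_i$ be supported in $[0,T]$, and fix $t_0,\dots,t_n\in(0,T]$. For $s\in[-1,1]^n$, define $h^s$ as follows. Run the KPZ evolution from $h$ for time $t_n$, apply $U^{k_n}_{s_n}$, run for time $t_{n-1}$, and so on, ending with time $t_0$. Call the noise used $\omega$. Then
$$P_{t_n}A_{k_n}\cdots A_{k_1}P_{t_0}\Phi(h)=\partial_{s_1}\cdots\partial_{s_n}\bE_\omega\Phi(h^s)\big|_{s=0}.$$
The bounds below are uniform in $s$, and they justify differentiating under the expectations. Write $D_x$ for the derivative with respect to $h(x)$.

\smallskip
\emph{Step 1: finite-time bounds.} Let $h$ have any tilted law and be independent of $\omega$. We claim that for each $p<\infty$ and each multi-index $\beta\in\{0,1\}^n$,
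\begin{equation}\label{tame1}
\|e^{\pm(h^s(y)-h(y))}\|_{L^p}\lesssim1,\qquad\|\partial_s^\beta h^s(y)\|_{L^p}\lesssim1\quad(\beta\ne0),
\end{equation}
\begin{equation}\label{tame2}
\|D_x\partial_s^\beta h^s(y)\|_{L^p}\le\kappa_p(x-y),\qquad\int\kappa_p(z)e^{C|z|}dz\lesssim_C1\quad\text{for all }C.
\end{equation}
The constants are uniform in $y$, in the $t_i$ and in the tilted law. The function $\kappa_p$ may depend on the $t_i$, but not on the law.

We induct on the stages of the construction. Let $g$ be the current field and $g'$ the next one. By \eqref{tilt} and the inductive hypothesis, $\|e^{g(z)-g(y)}\|_{L^p}\lesssim e^{C_p|z-y|}$.

At a KPZ stage of length $t$, Jensen's inequality gives
$$e^{\pm(g'(y)-g(y))}\le\int p_t(y-z)\big(e^{g(z)-g(y)}\bar\cZ_t(z,y)\big)^{\pm1}dz .$$
Together with (K1) this proves the first bound in \eqref{tame1}. It also shows that the polymer density of this stage has $L^p$ norm $\lesssim e^{C_p|y-z|}p_t(y-z)$. At the first stage this density is $D_zg'(y)$, which starts \eqref{tame2}. At later stages, each derivative of $g'(y)$ is a sum of products of averages, against this density, of products of derivatives of $g$. At most one factor carries $D_x$. So H\"older's and Minkowski's inequalities propagate the remaining bounds.

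At a linear stage,
$$g'(y)=g(y)+\int K_{s_i}(y-z)(g(z)-g(y))\,dz,\qquad K_{s_i}:=\sum_{m\ge1}\frac{s_i^m}{m!}(k_i'')^{*m}.$$
Both $K_{s_i}$ and $\partial_{s_i}K_{s_i}$ are bounded by a fixed function with all exponential moments. The claims follow from Jensen's and Minkowski's inequalities.

\smallskip
\emph{Step 2: the long polymers.} Fix the time $t$ in the integral defining $\Phi$. The fundamental solutions $\cZ_{t+\tau_j}$ in $\Phi$ are independent of $\omega$. Let $\rho_j$ be the density $M_{t+\tau_j}(\cdot|y_j)$ formed from them and from the \emph{original} path $h$. Write $\langle\cdot\rangle_j$ for its average and $\bar\rho_j:=\bE\rho_j$. Let $\rho_j^s$ be the density formed from $h^s$ instead, and put $\zeta:=h^s-h$. Then
$$\rho^s_j(y)=\frac{e^{\zeta(y)}\rho_j(y)}{\langle e^\zeta\rangle_j}\le e^{\zeta(y)}\langle e^{-\zeta}\rangle_j\,\rho_j(y).$$

Apply $D_x\partial_{s_1}\cdots\partial_{s_n}$ to $\varphi$. At least one factor $\eps^{1/2}$ appears, so the result is bounded by a constant times
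$$\eps^{1/2}\sum_j\int\rho_j(y)\Gamma(x,y)\,dy .$$
Here $\Gamma$ is a finite sum of products. Each product has one factor $|D_x\partial_s^\beta h^s(y)|$, and its other factors have the form $f(y)$ or $\langle f\rangle_i$. Each $f\ge0$ is a product of the absolute values of quantities in \eqref{tame1}.

Consider the probability measure with weight proportional to $\rho_j(y)\bar\rho_j(y)$. Conditionally on the $\cZ_{t+\tau_i}$, it gives $h$ a tilted law and leaves $\omega$ independent. So Step 1 bounds the moments of the first factor and of $f(y)$. For the remaining factors, use $\langle f\rangle_i^p\le\int\rho_i(z)f(z)^p\,dz$. For each $z$ the weight $\rho_j(y)\bar\rho_j(y)\rho_i(z)$ again gives a tilted law, and $\int\rho_i(z)\,dz=1$. By H\"older's inequality we obtain
\begin{equation}\label{gamma}
\E\big[\rho_j(y)\bar\rho_j(y)\Gamma(x,y)^4\big]\le\kappa(x-y)^4\,\E\bar\rho_j(y)^2,
\end{equation}
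where $\|\kappa\|_{L^1}\lesssim1$ and $\kappa$ does not depend on $\eps$ or $t$.

\smallskip
\emph{Step 3: conclusion.} Let $\Lambda\ge1$, and split according to whether $\Gamma\le\Lambda\kappa(x-y)$. By Cauchy-Schwarz and \eqref{gamma},
$$\big\|\bE[\rho_j(y)\Gamma1_{\Gamma>\Lambda\kappa}]\big\|_{L^2(\mu)}\le\Lambda^{-1}\kappa(x-y)\|\bar\rho_j(y)\|_{L^2(\mu)}.$$
By Minkowski's and Young's inequalities,
$$\bE\int\rho_j(y)\Gamma(x,y)\,dy\le\Lambda\,\kappa*\bar\rho_j(x)+e_j(x),\qquad\|e_j\|\le\Lambda^{-1}\|\kappa\|_{L^1}\|\bar\rho_j\| .$$
Multiply by $\eps^{1/2}$ and integrate in $t$ and in the $t_i$. Since $\Lambda$ is arbitrary, \eqref{size} shows that $c$ lies in $\cK$ and is dominated.

For the last claim, replace $D_x$ by $D_{x+r}-D_x$ and take $\Lambda=1$. The times $t_n\le t_*$ contribute $O(t_*\lambda^{1/2})$. For $t_*\le t_n\le T$, (K1) and \eqref{tilt} give
$$\|M_{t_n}(x+r|y)-M_{t_n}(x|y)\|_{L^p}\le o(1)\,e^{-|x-y|^2/4T}\qquad(r\to0),$$
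uniformly over tilted laws. The quantity in \eqref{tame2} is linear in this first kernel. So the same argument applies with $\|\kappa\|_{L^1}=o(1)$. Now let $t_*\to0$.
\end{proof}

\begin{corollary}\label{truncate}
Let $c=DW\Phi$ and $\delta>0$. There is an odd $k\in C_c^\infty$ with $[Hc-k*c]\le\delta$.
\end{corollary}

\begin{proof}
For large $\ell$, the part of $c$ at frequencies below $1/\ell$ is small in $[\cdot]$, by Proposition \ref{lowfreq}. The part above $\ell$ is small by the last claim of Proposition \ref{words}. Now take a smooth truncation of the kernel $1/(\pi x)$ at zero and at infinity. The multipliers of such truncations are uniformly bounded, and they converge to that of $H$ uniformly on the remaining frequencies.
\end{proof}

\section{Conclusion of proof of Theorem \ref{main}}\label{sec-end}

\begin{proposition}\label{resolvent}
For every observable $F$, every $\alpha>0$ and every $\theta\in\R$,
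$$\|\lambda R^\theta_\lambda F-\lambda R_\lambda F\|\to0\qquad\text{as }\eps\to0.$$
\end{proposition}

\begin{proof}
By \eqref{energy}, for $|\theta|<1/2$ we have $\lambda R_\lambda^\theta F=\sum\theta^nX_n$, where
$$X_0:=\Phi,\qquad X_{n+1}:=-R_\lambda D^*HDX_n .$$
We prove by induction that for each $n$ and $\delta>0$ there is a word $W$ with
\begin{equation}\label{ind}
[DX_n-DW\Phi]\le\delta,
\end{equation}
and that $\|X_n\|\to0$ when $n\ge1$.

For $n=0$, note that $\|L_0\Phi\|=\lambda\|\Phi-F\|\lesssim\lambda$. By \eqref{dissip}, $\|D(\Phi-P_s\Phi)\|\lesssim\lambda$ for $s\le1$. So we may take $W=I_\chi$ with $\chi(t)=2(1-t)_+$.

Assume \eqref{ind}, and put $c:=DW\Phi$. Choose $k$ by Corollary \ref{truncate}. The family $k*c$ is dominated. Choose $\eta$ so that $\eta^{1/2}[k*c]\le\delta$. Then use Proposition \ref{peaks} to choose $T$ so that $[(k*c)1_{E_{T,\eta}}]\le\delta$. Put
$$Y:=R_{1/T}D^*(k*c)=R_{1/T}A_kW\Phi .$$
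By \eqref{energy} and Lemma \ref{absorb},
\begin{equation}\label{step}
\limsup_{\eps\to0}\lambda^{-1/2}\|X_{n+1}+Y\|_\lambda\le C\delta
\end{equation}
with an absolute constant $C$. Since $T$ does not depend on $\eps$, \eqref{energy} also gives $\|Y\|^2\le2T\|k*c\|^2\lesssim\lambda$, which tends to zero. Hence $\limsup\|X_{n+1}\|\le C\delta$. As $\delta$ is arbitrary, $\|X_{n+1}\|\to0$.

It remains to replace $Y$ by a word. Let $\chi(t):=e^{-t/T}\min(1,(2-t/T')_+)$. Then
$$Y-I_\chi A_kW\Phi=\frac1{T'}\int_{T'}^{2T'}e^{-s/T}P_sY\,ds .$$
By \eqref{dissip}, the gradient of the right side has norm at most $(T')^{-1/2}\|Y\|$. Taking $T'$ large and using \eqref{step}, we obtain \eqref{ind} for $n+1$, with $O(\delta)$ in place of $\delta$. This closes the induction.

Finally, let $G$ be any family of unit vectors in $L^2$. The functions
$$\theta\mapsto\langle\lambda R^\theta_\lambda F-\lambda R_\lambda F,G\rangle$$
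are holomorphic and uniformly bounded on $|\operatorname{Im}\theta|<1/2$, by Proposition \ref{wp}. Each of their Taylor coefficients at the origin tends to zero. By Montel's theorem they tend to zero on the whole strip. Since $G$ is arbitrary, the proposition follows.
\end{proof}

We now pass from resolvents to semigroups. Since $\varphi$ ignores common constants, (K2) gives $\|P_tF-F\|\lesssim\eps^{1/2}(1+t)^{1/3}$. By Proposition \ref{resolvent},
$$\limsup_{\eps\to0}\|F-\lambda R^\theta_\lambda F\|\lesssim\alpha^{-1/3},$$
with a constant independent of $\alpha$. We also have $\|P^\theta_tF-F\|\le(2+\lambda t)\|F-\lambda R^\theta_\lambda F\|$. So the bounded functions $t\mapsto\langle(P^\theta_{\eps^{-3/2}t}-P_{\eps^{-3/2}t})F,G\rangle$ are asymptotically equicontinuous. Their Laplace transforms tend to zero. Hence, for every fixed $t\ge0$,
\begin{equation}\label{semigroup}
\|P^\theta_{\eps^{-3/2}t}F-P_{\eps^{-3/2}t}F\|\to0 .
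\end{equation}

The class of observables is preserved by $P_{\eps^{-3/2}t}$. It is also preserved by multiplication by an observable with all $\tau_j=0$. We may therefore apply \eqref{semigroup} repeatedly in the Markov formula for a multi-time expectation, starting from the last time. This shows that the rescaled spatial increments of the height have the same joint limit for every $\theta$. It remains to recover the additive constant.

\begin{lemma}\label{height}
For $\psi\in C_c^\infty$, the stationary solution satisfies
$$\E|u(t)(\psi)-u(0)(\psi)|^2\lesssim(1+\theta^2)(1+t)^{4/3}\|\psi'\|_{L^2}^2 .$$
\end{lemma}

\begin{proof}
In this proof put $\lambda:=1/(1+t)$, $Y:=u(\psi)$, $\Psi^\theta:=\lambda R^\theta_\lambda Y$ and
$$e(\theta):=\lambda\|Y-\Psi^\theta\|^2+\tfrac12\|D\Psi^\theta\|^2 .$$
By \eqref{energy} and (K2),
$$e(0)=\lambda\langle Y-\Psi^0,Y\rangle=\frac\lambda2\int_0^\infty\!\!\int\lambda e^{-\lambda s}\|\psi(\cdot+x)-\psi\|_{L^2}^2\,S(s,dx)\,ds\lesssim\lambda^{-1/3}\|\psi'\|_{L^2}^2 .$$
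Since $\Psi^\theta-\Psi^0=-\theta R^\theta_\lambda D^*HD\Psi^0$, \eqref{energy} gives $e(\theta)\lesssim(1+\theta^2)e(0)$.

Now $L_\theta\Psi^\theta=-\lambda(Y-\Psi^\theta)$, and the Dynkin martingale of $\Psi^\theta$ has variance $t\|D\Psi^\theta\|^2$. Writing $Y=\Psi^\theta+(Y-\Psi^\theta)$, we obtain $\E|Y(u(t))-Y(u(0))|^2\lesssim(1+t)e(\theta)$.
\end{proof}

Let $g_t$ be the primitive of $u(t)$ vanishing at the origin. Let $\phi\in C_c^\infty$ have integral one, and put $\phi_\ell:=\ell^{-1}\phi(\cdot/\ell)$. Apply the lemma with $\psi'=\phi_\ell-\phi_{\ell'}$. It shows that $\int(g_t-g_0)\phi_\ell$ converges in $L^2$ as $\ell\to\infty$. We define $\mathsf h(t,\cdot)$ to be $g_t$ minus this limit. Then
\begin{equation}\label{window}
\mathsf h(t,x)=g_t(x)-\int(g_t-g_0)\phi_\ell+O_{L^2}\big((1+t)^{2/3}\ell^{-1/2}\big).
\end{equation}

For $\theta=0$ the ergodic theorem gives $\mathsf h(t,x)=h_t(x)+t/24$. In that case Theorem \ref{main} follows from (K3) by conditioning on $B$.

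For general $\theta$, take $\ell=\Lambda/\eps$ in \eqref{window}. After rescaling, the error is $O_{L^2}(\Lambda^{-1/2})$. Each rescaled $g_t$ is a Brownian motion, so the integral can be approximated by Riemann sums, uniformly in $\eps$. The other terms thus depend only on increments, whose joint limit is the same as for $\theta=0$. Letting $\Lambda\to\infty$ proves Theorem \ref{main}.

For Corollary \ref{cor}, recall that $\mathfrak h(1,0)$ has the Baik-Rains distribution. The upper bound on the variance is \eqref{window} with $\ell=t^{2/3}$. The lower bound follows from the convergence in law.

\section{Remarks}

We used only two properties of $H$. It is a bounded, real, skew Fourier multiplier. Its symbol is a bounded limit, locally uniformly away from the origin, of Fourier transforms of odd test functions. The theorem therefore also holds for the intermediate long wave equation at any depth $d$, for which the symbol is $-i(\coth(dq)-1/(dq))$.

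The argument does not cover KdV dispersion, which is not bounded by the Dirichlet form. It also gives no uniformity as $|\theta|\to\infty$, so it says nothing about the inviscid equation.

Since \eqref{semigroup} is a strong $L^2(\mu)$ estimate, the comparison of increments with the KPZ equation extends to initial laws whose densities are bounded in $L^2(\mu)$. An example is Brownian motion plus $\eps^{-1/2}f(\eps x)$ with $f'\in L^2$. We do not treat flat or wedge data, and we do not obtain a rate of convergence.

\end{document}
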